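\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bR{\mathbb R}\def\bC{\mathbb C}\def\bZ{\mathbb Z}\def\bP{\mathbb P}
\def\fg{\mathfrak g}\def\ft{\mathfrak t}\def\fb{\mathfrak b}
\def\pA{\mathcal A}\def\pC{\mathcal C}\def\pL{\mathcal L}\def\pR{\mathcal R}
\def\ha{{\hat\alpha}}\def\db{\overline\partial}\def\oX{\overline X}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Instantons and Parabolic Bundles\\ for All Groups and All Holonomies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

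\begin{abstract}
Instantons on a multi-Taub-NUT space are expected to be classified by holomorphic bundles, with flags, on a compactification. We prove this Kobayashi-Hitchin correspondence for every compact connected structure group, every asymptotic holonomy and every complex structure, calorons included. We also show that every instanton of finite action is Abelian at infinity up to an error $O(r^{-2})$, which answers a question of Cherkis and Stern. In particular, the monads of Cherkis and Hurtubise classify instantons with non-generic holonomy as well.
\end{abstract}

\tableofcontents

\section{Introduction}

On a K\"ahler surface, an anti-self-dual connection amounts to a holomorphic bundle together with a Hermitian-Yang-Mills metric. When the surface is not compact, one hopes to trade the behaviour of the metric at infinity for algebraic data on a compactification. For the multi-Taub-NUT space $X$ with $k$ centres the compactification $\oX$ is a rational surface, and the expected picture is
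$$
\begin{pmatrix}\text{Framed}\\ G\text{-instantons}\\ \text{on }X\end{pmatrix}
\leftrightarrow
\begin{pmatrix}\text{Holomorphic bundles on }\oX,\\ \text{with flags on two curves,}\\ \text{trivialized on a third}\end{pmatrix}
\leftrightarrow
\begin{pmatrix}\text{Monads and}\\ \text{bow complexes}\\ (G\text{ classical})\end{pmatrix}.
$$
This paper establishes the left-hand arrow in general.

Cherkis and Hurtubise \cite{CH1} worked out the holomorphic data, and the right-hand arrow, for $G=SU(2)$ and $k=1$. They assume that the holonomy around the circle fibre at infinity is generic. In \cite{CH2} they treat the classical groups and all $k$, again for generic holonomy, and list the passage from bundles back to instantons as conjectural. For $U(n)$ with generic holonomy one can now go around by way of bows: Nakajima and Takayama \cite{NT} relate bow complexes to bow solutions, and Cherkis, Larra\'in-Hubach and Stern \cite{CLS} prove that the bow construction is complete. Unitary calorons, the case $k=0$, are treated through the Nahm transform in \cite{ChH,Ta}. That route is closed to the exceptional groups. For general $G$, Norbury \cite{No} constructed a large class of calorons, conjecturally all of them, and Foscolo and Ross \cite{FR} constructed calorons by gluing.

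For non-generic holonomy even the boundary conditions were unsettled. Cherkis and Stern \cite{CS} proved that the curvature always decays quadratically, and that the connection is Abelian at infinity up to $o(1/r)$. They ask whether the error is in fact $O(r^{-2})$, as it is in the generic case. The difference matters for classification, since an error $o(1/r)$ need not be integrable along a ray.

We prove the following, for any compact connected $G$ and any $k\geq0$.
\begin{itemize}
\item Framed instantons, with arbitrary holonomy and magnetic charge, are in bijection with framed parabolic bundles on $\oX$. There is no stability condition, and any complex structure of the hyperk\"ahler family may be used (Theorem~\ref{main}).
\item Every instanton of finite action can be framed, and differs from an Abelian solution by $O(r^{-2})$ (Theorem~\ref{asymp}). The classification therefore omits nothing.
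\end{itemize}
The second result takes the quadratic curvature decay of \cite{CS} as its starting point. The first is independent of \cite{CS}. Neither uses a Nahm transform.

Our model is Jarvis's classification of monopoles on $\bR^3$ \cite{Ja}. The role of the magnetic charge when symmetry breaking is not maximal goes back to Murray \cite{Mu}, and the use of affine roots to Garland and Murray \cite{GM}. We solve for the metric by exhaustion and a barrier, as in \cite{Do,NR}, and we obtain convergence at infinity from a gradient inequality, in the manner of Simon \cite{Si}. We begin with the definitions.

\section{Objects of Study}

\subsection{The multi-Taub-NUT manifold}

Write points of $\bR^3$ as $x=(\eta,t)\in\bC\times\bR$. Fix $\ell>0$ and distinct points $\nu_j=(\eta_j,t_j)$, $j=1,\dots,k$, and set $r=|x|$, $r_j=|x-\nu_j|$. The manifold $X$ has a circle action with quotient $\bR^3$ and one fixed point over each $\nu_j$. Its metric is
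$$
g=V|dx|^2+V^{-1}\varpi^2,\qquad V=\ell+\sum_j\frac1{2r_j},\qquad d\varpi=*dV .
$$
Here $\varpi(\partial_\theta)=1$, where $\partial_\theta$ generates the action, with period $2\pi$. For $k=0$ we have $X=\bR^3\times S^1$. On invariant functions the Laplacian is $\Delta_X=V^{-1}\Delta$, where $\Delta=\sum\partial_{x_i}^2$.

\subsubsection{Fixing a complex structure}

We take $d\eta$ and $Vdt+i\varpi$ as $(1,0)$-forms. Every complex structure of the family has this form after a rotation of $\bR^3$, since we allow the $\eta_j$ to coincide. For $k>0$ put
$$
W=\frac1k\sum_j\frac1{2r_j},\qquad \rho_\pm=\prod_j\big(r_j\pm(t-t_j)\big)^{1/k},\qquad q=\prod_j(\eta-\eta_j)^{1/k},
$$
where $q$ is defined for large $|\eta|$, with $q\sim\eta$. For $k=0$ put $W=1/(2r)$, $\rho_\pm=r\pm t$ and $q=\eta$. In both cases
\begin{equation}\label{basic}
V=\ell+kW,\qquad \partial_t\log\rho_\pm=\pm2W,\qquad \rho_+\rho_-=|q|^2 .
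\end{equation}
Fix a large $R_0$. The end of $X$ is covered by the two sets
$$U_\pm=\{|\eta|>R_0\}\cup\{\pm t>R_0\},$$
and $\log\rho_\pm$ is smooth and harmonic on $U_\pm$.

By \cite{Hi,Le} there are holomorphic functions $\xi,\psi$ on $X$ with
$$
\xi\psi=\prod_j(\eta-\eta_j),\qquad |\xi|^2=e^{2\ell t}\rho_+^k,\qquad |\psi|^2=e^{-2\ell t}\rho_-^k .
$$
The pair $(\eta,\xi)$ identifies $\{\xi\ne0\}$ with $\bC\times\bC^*$, and $(\eta,\psi)$ does the same for $\{\psi\neq0\}$. Put $z_+=1/\xi$ and $z_-=1/\psi$. The surface $\oX$ is obtained by adding three projective lines:
\begin{itemize}
\item $C_+$, given by $z_+=0$, where $t\to+\infty$;
\item $C_-$, given by $z_-=0$, where $t\to-\infty$;
\item $L$, given by $\eta=\infty$, near which $(1/\eta,\xi)$ identifies $\oX$ with the product of a disc and $\bP^1$.
\end{itemize}
Thus $\oX$ is $\bP^1\times\bP^1$ blown up $k$ times along $\xi=0$. The curves $C_+,C_-$ are the $C_\infty,C_0$ of \cite{CH1,CH2}.

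\subsection{Instantons}

Let $G\subset U(N)$ be a compact connected group, with complexification $G^c$. An \emph{instanton} is a principal $G$-bundle $P\to X$ with a connection $A$ whose curvature $F_A$ is anti-self-dual and square integrable. Its complexification is a holomorphic $G^c$-bundle. Conversely, a reduction $h$ of a holomorphic $G^c$-bundle to $G$, which we call a \emph{metric}, has a Chern connection. This is anti-self-dual exactly when $\Lambda F_h=0$, where $\Lambda$ is contraction with the K\"ahler form.

\subsubsection{Holonomy and charge}

Fix a maximal torus $T$ and positive roots, and let $B_\pm\subset G^c$ be the corresponding opposite Borel subgroups. Put $\ft=i\,\mathrm{Lie}(T)$ and $\Gamma=\{\kappa\in\ft:e^{2\pi i\kappa}=1\}$. A \emph{type} is a pair $(\mu,\kappa)\in\ft\times\Gamma$. It is \emph{normalized} if there is an $\epsilon_0>0$ such that
\begin{equation}\label{normal}
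0\le\alpha\Big(\frac{\mu+\epsilon\kappa}{1+\epsilon k}\Big)\le1
\qquad\text{for all positive roots $\alpha$ and all }0\le\epsilon\le\epsilon_0 .
\end{equation}
The affine Weyl group acts on types. The Weyl group acts diagonally, and a coroot $\lambda$ acts by $(\mu,\kappa)\mapsto(\mu+\lambda,\kappa+k\lambda)$. This induces the usual action on the segment $(\mu+\epsilon\kappa)/(1+\epsilon k)$. A short initial piece of the segment lies in some closed alcove, so every orbit contains a normalized type. Note that $\mu$ may lie on any face of the alcove.

\subsubsection{Abelian solutions and framings}

Given a type, let $E_0$ be the holomorphic $G^c$-bundle on $U_+\cup U_-$ with frames $e_\pm$ on $U_\pm$, related by $e_-=e_+q^\kappa$. Give it the \emph{model metric} $P_0$, for which the frames
$$e_\pm\exp\Theta_\pm,\qquad \Theta_\pm=\ell t\mu\pm\tfrac12\kappa\log\rho_\pm ,$$
are unitary. By \eqref{basic} the two prescriptions agree. Since $\Theta_\pm$ is harmonic, the Chern connection $A_0$ is anti-self-dual. In the unitary frames it is
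\begin{equation}\label{model}
A_0=-i(\tau\varpi+\beta),\qquad \tau=\frac{\ell\mu+W\kappa}{V},\qquad d\beta=-\kappa*dW ,
\end{equation}
with $\beta$ pulled back from $\bR^3$. So $e^{2\pi i\mu}$ is the holonomy at infinity and $\kappa$ is the magnetic charge. Write $\nabla_0$ for the covariant derivative. Sections of $\ad E_0$ and automorphisms of $E_0$ are always measured in the model metric, through the representation $\bC^N$.

\begin{definition}
A \emph{framing} of type $(\mu,\kappa)$ of an instanton is an isomorphism $\varphi:P_0\to P$, defined outside a compact set, such that $a=\varphi^*A-A_0$ satisfies
\begin{equation}\label{framing}
|\nabla_0^ja|=O(r^{-1-\delta})\qquad\text{for some $\delta>0$ and all }j\ge0 .
\end{equation}
An isomorphism of framed instantons is an isomorphism $\iota$ of bundles with connection such that $\varphi_2^{-1}\iota\varphi_1\to1$ at infinity.
\end{definition}

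\subsection{Holomorphic data}

A \emph{framed parabolic bundle of degree $\kappa$} consists of:
\begin{itemize}
\item a holomorphic $G^c$-bundle $E$ on $\oX$;
\item a reduction to $B_+$ along $C_+$ and a reduction to $B_-$ along $C_-$, such that the line bundle associated to each character $\chi$ of $T$ has degree $0$ on $C_+$ and degree $-\chi(\kappa)$ on $C_-$;
\item a holomorphic frame along $L$, which lies in these reductions at the points $L\cap C_\pm$.
\end{itemize}
A local frame is called \emph{adapted} if it lies in the reductions along $C_\pm$.

\section{Holomorphic Geometry at Infinity}

In this section and the next, $(\mu,\kappa)$ is normalized, and $R_0$ is so large that $W/\ell\le\epsilon_0$ on $U_+\cup U_-$.

\subsection{Affine weights}

An \emph{affine weight} is a pair $\ha=(\alpha,n)$, where $\alpha$ is a root or zero and $n\in\bZ$. It is positive if $n>0$, or if $n=0$ and $\alpha$ is a positive root. Otherwise we write $\ha\le0$. Set
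$$\ha(\mu)=\alpha(\mu)+n,\qquad \ha(\kappa)=\alpha(\kappa)+nk .$$
Take a unit vector $Z$ in the weight space $\fg_\alpha$. Let $s^+$ be the section of $\ad E_0$ equal to $\xi^{-n}Z$ in the frame $e_+$, and let $s^-$ be the section equal to $\psi^nZ$ in the frame $e_-$. Then $s^-=q^{\ha(\kappa)}s^+$, and the lengths of $s^\pm$ are
$$N^\pm_\ha=e^{-\ell t\ha(\mu)}\rho_\pm^{\mp\ha(\kappa)/2}.$$

\begin{lemma}\label{weights}
\begin{enumerate}
\item On $U_\pm$, the length $N^\pm_\ha$ is non-increasing in $t$ if $\ha>0$, and non-decreasing if $\ha\le0$.
\item Let $\pm\ha\ge0$. Either $N^\pm_\ha=O(r^{-1/2})$ on each cone $\pm t\ge cr$, $c>0$, or else $\ha(\mu)=\ha(\kappa)=0$. In the second case $s^+=s^-$ is a parallel section over the whole end.
\item Let $\gamma$ be a smooth $G^c$-valued function near a point of $C_\pm\setminus L$, with values in $B_\pm$ along $C_\pm$. The automorphism of $E_0$ given by $\gamma$ in the frame $e_\pm$ is bounded near that point, as is its inverse.
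\end{enumerate}
\end{lemma}

\begin{proof}
Condition \eqref{normal} says that $\ha(\mu)+\epsilon\ha(\kappa)\ge0$ for all $\ha\ge0$ and $0\le\epsilon\le\epsilon_0$. By \eqref{basic},
$$\partial_t\log N^\pm_\ha=-\ell\ha(\mu)-W\ha(\kappa),$$
which gives the first statement.

For the second, take the upper sign. If $\ha(\mu)>0$ the decay is exponential. Otherwise $\ha(\mu)=0$ and $\ha(\kappa)$ is a non-negative integer, while $\rho_+$ is comparable to $r$ on the cone. If that integer is zero, $s^+=s^-$ is a holomorphic section of constant length of a line bundle, and so is parallel. The lower sign is symmetric.

For the third, write $\gamma=\gamma_0e^{v_1}e^{v_2}$, where $\gamma_0(\eta)\in T^c$, where $v_1(\eta)$ lies in the nilradical of $\fb_\pm$, and where $v_2=O(|z_\pm|)$. The lengths of $v_1$ and $v_2$ are bounded by multiples of finitely many $N_\ha^\pm$ with $\pm\ha>0$. These are bounded by the first statement.
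\end{proof}

\subsection{Charts at the scale of the radius}

The circle fibres are short compared with $r$, so we unwrap them.

\begin{lemma}\label{charts}
Each point $y$ with $\rho=r(y)$ large is the centre of a holomorphic immersion of the unit ball of $\bC^2$ into $\{|x-x(y)|\le\rho/10\}$, on which the following are bounded with all derivatives, uniformly in $y$:
\begin{itemize}
\item the functions $x/\rho$, the coframe $(dx/\rho,\varpi/\rho)$ and its dual frame, and hence $\rho^{-2}g$ and its inverse;
\item the model metric and its inverse, in a suitable holomorphic frame.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $t(y)\ge0$, and let $w=\log\xi$, a multivalued function. Then
\begin{equation}\label{dw}
dw=Vdt+i\varpi+k(\partial_\eta\log\rho_+)\,d\eta,\qquad
\Theta_+=\mu\,\mathrm{Re}\,w+\tfrac12(\kappa-k\mu)\log\rho_+ .
\end{equation}
On the region in question $\log(\rho_+/\rho)$ is bounded, and its $j$-th derivatives in $x$ are $O(\rho^{-j})$. Take the coordinates $(\eta-\eta(y),w-w(y))/(c\rho)$, with $c$ small and fixed. Take the frame $e_+\exp(w\mu+\frac12(\kappa-k\mu)\log\rho)$. If $t(y)\le0$, use $w=-\log\psi$ and $e_-$ in the same way.
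\end{proof}

We write $O_*(r^{-p})$ for a quantity which is $O(r^{-p})$ in these charts, together with all its derivatives.

\subsection{Three frames for a parabolic bundle}

We use two standard consequences of $H^1(\bP^1,\mathcal O)=0$. A holomorphic $G^c$-bundle on the product of $\bP^1$ and a disc, trivial on the central $\bP^1$, is trivial after shrinking the disc. A $B_\pm$-bundle on $\bP^1$ whose associated line bundles all have degree zero is trivial.

\begin{proposition}\label{frames}
A framed parabolic bundle of degree $\kappa$ has an adapted holomorphic frame $f_\infty$ on a neighbourhood $\{|\eta|>R\}$ of $L$, extending the given frame on $L$. It also has adapted holomorphic frames $f_\pm$ on sets $\{\eta\in\bC,\ |z_\pm|<\epsilon\}$, with the following property.

Let $\Psi_\infty,\Psi_\pm$ be the isomorphisms from $E_0$ to $E$ given by $e_+\mapsto f_\infty$ and $e_\pm\mapsto f_\pm$. Then $\Psi_\pm=\Psi_\infty e^{v_\pm}$ on the overlaps, where $v_\pm$ are holomorphic sections of $\ad E_0$. There are parallel sections $c_\pm$ of $\ad E_0$ over the end such that, for $|\eta|>R$ and $r$ large in any cone $\pm t\ge cr$,
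\begin{equation}\label{vest}
|v_\pm-c_\pm/\eta|\le C\big(|\eta|^{-2}+|\eta|^{-1}r^{-1/2}\big).
\end{equation}
\end{proposition}

\begin{proof}
Extend the frame from $L$ to a neighbourhood. The two reductions become a map from a disc about $\eta=\infty$ to $G^c/B_+\times G^c/B_-$, passing through the base point. The orbit map from $G^c$ to this product is a submersion, so we can make the frame adapted. This is $f_\infty$. It is unique up to a holomorphic $T^c$-valued function of $\eta$ equal to $1$ at $\infty$.

Consider $E$ on $\bC\times\{|z_\pm|<\epsilon\}$. Extend it to $\bP^1\times\{|z_\pm|<\epsilon\}$ by declaring $\Psi_\infty(e_\pm)$ to be a frame at $\eta=\infty$. For the upper sign this frame is $f_\infty$, and for the lower sign it is $f_\infty q^\kappa$. By the degree conditions, the resulting $B_\pm$-bundle on $z_\pm=0$ has degree zero, and so is trivial.

After shrinking $\epsilon$, the extended bundle therefore has a global frame $f_\pm$ which agrees with $\Psi_\infty(e_\pm)$ at $\eta=\infty$. It is adapted, since a frame of a trivial bundle on $\bP^1$ is determined by its value at one point. Thus $f_\pm=\Psi_\infty(e_\pm)\gamma_\pm$, with $\gamma_\pm(\infty,z)=1$ and $\gamma_\pm(\eta,0)\in B_\pm$. After enlarging $R$ and shrinking $\epsilon$, we may put $v_\pm=\log\gamma_\pm$. In the frame $e_\pm$,
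$$v_\pm=v_0(\eta)+z_\pm v_1(\eta)+O(|z_\pm|^2/|\eta|),$$
where $v_0\in\fb_\pm$, and $v_0,v_1$ are holomorphic and vanish at $\eta=\infty$.

The first two terms involve only affine weights with $\pm\ha\ge0$. The remainder is controlled by the weights $(\alpha,\pm2)$, for which $\ha(\mu)\neq0$. Now apply Lemma~\ref{weights}(2), taking for $c_\pm$ the coefficient of $1/\eta$ in the parallel components.
\end{proof}

\begin{definition}
Suppose that the holomorphic bundle of a framed instanton is identified with the restriction to $X$ of a framed parabolic bundle. The two are \emph{matched} if
\begin{itemize}
\item[(M1)] $\varphi^{-1}\Psi_\infty\to1$ as $|\eta|\to\infty$, uniformly along the fibres of $\eta$;
\item[(M2)] $\varphi^{-1}\Psi_\pm$ and its inverse stay bounded as $t\to\pm\infty$, locally uniformly in $\eta$.
\end{itemize}
\end{definition}

By the uniqueness statement for $f_\infty$, condition (M1) does not depend on choices. By Lemma~\ref{weights}(3), condition (M2) can be tested with any smooth adapted local frames.

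\section{The Correspondence}

Fix an invariant inner product on $\fg$, and carry it to $\ft$ by multiplication by $i$. Let $c(E)=-\frac1{8\pi^2}\int_{\oX}\langle F\wedge F\rangle$ be the corresponding characteristic number. For $SU(n)$ and the form $-\tr(xy)$ this is $c_2(E)$.

\begin{theorem}\label{main}
Let $G$ be compact and connected, let $k\geq0$, and let $(\mu,\kappa)$ be a normalized type. The following data, taken up to isomorphism, are equivalent:
\begin{enumerate}
\item a framed instanton on $X$ of type $(\mu,\kappa)$;
\item a framed instanton of this type with $|\nabla_0^ja|=O(r^{-2-j})$ for all $j\geq0$;
\item a framed parabolic bundle $E$ on $\oX$ of degree $\kappa$.
\end{enumerate}
An instanton corresponds to the bundle with which it is matched, and its action is
\begin{equation}\label{action}
\frac1{8\pi^2}\|F_A\|_{L^2}^2=c(E)-\langle\mu,\kappa\rangle+\frac k2|\mu|^2 .
\end{equation}
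\end{theorem}

The equivalence follows from Propositions \ref{up}, \ref{down} and \ref{unique} below. Formula \eqref{action} is proved last.

\subsection{From bundles to instantons}

We need two results about metrics on holomorphic vector bundles.
\begin{itemize}
\item On a compact K\"ahler manifold with non-empty boundary, $\Lambda F_h=0$ has a unique solution with prescribed boundary values. It is the limit of the heat flow from any metric with those boundary values \cite{Do}.
\item If $\Lambda F_h=0$ on a trivial bundle over a ball, and $C^{-1}\le h\le C$, then all derivatives of $h$ are bounded on smaller balls, in terms of $C$ and bounds for the K\"ahler metric \cite[Proposition 1]{BS}, \cite[Theorem C.1]{JW}.
\end{itemize}
We apply them through $\bC^N$. The heat flow restricts to a parabolic flow of reductions to $G$, so by uniqueness it preserves them. The first result therefore holds for $G^c$-bundles; compare \cite{Sm}.

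\begin{proposition}\label{up}
Every framed parabolic bundle of degree $\kappa$ is matched with a framed instanton of type $(\mu,\kappa)$ for which $|\nabla_0^ja|=O(r^{-2-j})$.
\end{proposition}

\begin{proof}
\emph{An approximate solution.} Let $\chi_\pm$ be a smooth cutoff function of $\pm t/r$, equal to $0$ for $\pm t/r\le\frac12$ and to $1$ for $\pm t/r\ge\frac34$. Put
$$
y_\infty=\frac{(r+t)c_++(r-t)c_-}{2r\eta},\qquad y=y_\infty-\frac{\chi_+c_++\chi_-c_-}{\eta}.
$$
Since $(r\mp t)/(2r\eta)=\partial_\eta\log(r\pm t)$, the section $y_\infty$ is harmonic away from the $t$-axis. Where $\chi_\pm=1$ we have
$$y=(c_\mp-c_\pm)\,\partial_\eta\log(r\pm t),$$
which is smooth and harmonic across the axis. Hence $y=O_*(1/r)$ on the whole end. For large $r$ define
$$\Psi=\Psi_\infty\exp(\chi_+v_++\chi_-v_-)\exp(y),$$
read as $\Psi_\pm e^y$ where $\chi_\pm=1$. Let $h_0$ be the metric $\Psi(P_0)$, extended in any way over the rest of $X$.

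On $|t|\le\frac78r$, estimate \eqref{vest} and Cauchy's estimates give
$$\Psi=\Psi_\infty\exp\big(y_\infty+O_*(r^{-3/2})\big).$$
So near every distant point, $\Psi$ is a holomorphic isomorphism composed with $e^{\zeta}$, where $\zeta$ is the sum of a harmonic section of size $O_*(1/r)$ and an error $O_*(r^{-3/2})$. The part of $\Lambda F_{h_0}$ linear in $\zeta$ is a constant multiple of $\nabla_0^*\nabla_0(\zeta+\zeta^*)$. It follows that
\begin{equation}\label{error}
r^2\Lambda F_{h_0}=O_*(r^{-3/2}).
\end{equation}

\emph{A barrier.} The function $U(\rho)=2(1+\rho)^{-1}-(1+\rho)^{-3/2}$ is positive, decreasing and convex, and
$$-U''-\frac2\rho U'\ge\Big(\frac1\rho+\frac34\Big)(1+\rho)^{-7/2}.$$
Put $u=\sum_jU(r_j)$ if $k>0$, and $u=U(\sqrt{1+r^2})$ if $k=0$. The $r_j$ are smooth on $X$, so $u$ is smooth. It satisfies
$$0<u\le C(1+r)^{-1},\qquad -\Delta_Xu\ge c(1+r)^{-7/2}.$$

\emph{The exact solution.} Let $h_n$ solve $\Lambda F_{h_n}=0$ on $\{r\le n\}$, with $h_n=h_0$ on the boundary. Let $\lambda$ be the logarithm of the largest eigenvalue of $h_0^{-1}h_n$. We claim that $\lambda\le Mu$, with $M$ independent of $n$.

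Otherwise $\lambda-Mu$ has an interior maximum, at a point $p$. Choose a local holomorphic section $\sigma$ of the vector bundle such that $\sigma(p)$ is a top eigenvector and $\nabla_{h_0}\sigma(p)=0$. Then
$$\log|\sigma|^2_{h_n}-\log|\sigma|^2_{h_0}-Mu$$
also has a local maximum at $p$. The first term is subharmonic, and the Laplacian of the second at $p$ is $O(|\Lambda F_{h_0}|)$. By \eqref{error}, the total Laplacian at $p$ is positive once $M$ is large. This is a contradiction.

The same argument applies to the dual bundle, so $|\log(h_0^{-1}h_n)|\le Mu$ in operator norm. By the interior estimate, a subsequence converges smoothly on compact sets to a metric $h=h_0e^S$, with $\Lambda F_h=0$ and $|S|=O(1/r)$.

\emph{Decay.} On each chart of Lemma~\ref{charts}, one of $\Psi_\infty,\Psi_\pm$ differs from $\Psi$ by a factor $1+O_*(1/r)$. Use it to trivialize $E$. The interior estimate bounds $h$ with all derivatives. The difference $h-h_0$ then satisfies a linear elliptic system whose coefficients are bounded with all derivatives, and whose right-hand side is $O_*(r^{-3/2})$. Schauder estimates give $S=O_*(1/r)$.

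The map $\varphi=e^{-S/2}\Psi$ is unitary from the model metric to $h$. In each chart it differs from a holomorphic map by a factor $1+O_*(1/r)$. In terms of $g$ this says that $|\nabla_0^ja|=O(r^{-2-j})$. In particular $F_h=O(r^{-2})$ is square integrable. Finally, $\varphi^{-1}\Psi_\infty=1+O(1/|\eta|)$ by \eqref{vest}, and $\varphi^{-1}\Psi_\pm\to1$ as $t\to\pm\infty$. So (M1) and (M2) hold.
\end{proof}

\subsection{From instantons to bundles}

When $\mu$ lies on a wall, growth rates of sections need not determine a full flag. We obtain one by imposing boundary conditions on each affine weight separately.

\begin{proposition}\label{down}
Every framed instanton of type $(\mu,\kappa)$ is matched with a framed parabolic bundle of degree $\kappa$.
\end{proposition}

\begin{proof}
Take $R$ large, and then $\sigma_0$ large. We work on three regions, each with a fibre coordinate $w$, with $\sigma=\mathrm{Re}\,w$, and with a frame:
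$$
\begin{array}{lll}
\pR_\infty=\{|\eta|>R\},& w=\log\xi,& e_+;\\
\pR_+=\{|\eta|<2R,\ \sigma>\sigma_0\},& w=\log\xi,& e_+;\\
\pR_-=\{|\eta|<2R,\ \sigma<-\sigma_0\},\quad& w=-\log\psi,\quad& e_- .
\end{array}
$$
Write $a^{0,1}=a_w\,d\bar w+a_\eta\,d\bar\eta$. All derivatives of positive order of $\log\rho_\pm$ are bounded on $U_\pm$. By \eqref{dw} and \eqref{framing}, the sections $a_w,a_\eta$ and all their coordinate derivatives therefore have length $O(r^{-1-\delta})$.

\emph{A Banach Lie algebra.} In each region the fibres of $\eta$ are cylinders $J\times S^1$, where $J$ is a line or a half-line. A section of $\ad E_0$ on such a cylinder has a Fourier expansion
$$u=\sum_\ha u^\ha,\qquad u^\ha=u_\ha(\sigma)e^{-nw},\qquad u_\ha(\sigma)\in\fg_\alpha,$$
and $|u^\ha|=|u_\ha|N_\ha^\pm$. Set
$$\|u\|=\sum_\ha\sup_J|u^\ha|,\qquad \|u\|_1=\sum_\ha\int_J|u^\ha|\,d\sigma .$$
Weights add under the bracket, so
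$$\|[u,v]\|\le C\|u\|\|v\|,\qquad \|[u,v]\|_1\le C\|u\|\|v\|_1 .$$
Let $\pA$ consist of the continuous $u$ with $\|u\|<\infty$ which satisfy, at whichever ends of $J$ are infinite,
$$
|u^\ha|\to0\ \text{ as }\sigma\to+\infty\ \text{ for }\ha\le0,\qquad
|u^\ha|\to0\ \text{ as }\sigma\to-\infty\ \text{ for }\ha>0 .
$$
A sum of positive weights is positive, and a sum of non-positive weights is non-positive. Hence $\pA$ is a Banach Lie algebra.

If $u\in\pA$ is holomorphic in $w$, its coefficients $u_\ha$ are constant. Lemma~\ref{weights}(1) then gives the following.
\begin{itemize}
\item[(H)] On $\pR_\infty$ such a $u$ vanishes. On $\pR_+$ it has only positive weights, and on $\pR_-$ only non-positive ones. So on $\pR_\pm$ it extends holomorphically to $z_\pm=0$, with value in $\fb_\pm$.
\end{itemize}

\emph{Solving along the fibres.} Define an operator $K$ by
$$
(Kf)_\ha(\sigma)=2\int_{\inf J}^\sigma f_\ha\quad(\ha>0),\qquad
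(Kf)_\ha(\sigma)=-2\int_\sigma^{\sup J}f_\ha\quad(\ha\le0).
$$
Then $\partial_{\bar w}Kf=f$. By Lemma~\ref{weights}(1), the length $|(Kf)^\ha|$ is at most twice the integral of $|f^\ha|$ over the same range. Hence $Kf\in\pA$ and $\|Kf\|\le2\|f\|_1$.

The Fourier components of $a_w$ and $a_\eta$ are $O((1+n^2)^{-1}r^{-1-\delta})$. Thus $a_\eta\in\pA$, while $\|a_w\|_1$ is $O(|\eta|^{-\delta})$ on $\pR_\infty$ and $O(\sigma_0^{-\delta})$ on $\pR_\pm$. By the contraction principle, the equation
$$u=-K\Big(\frac{\ad u}{e^{\ad u}-1}\,a_w\Big)$$
has a unique small solution in $\pA$, and $\|u\|\le C\|a_w\|_1$. The automorphism $\gamma=e^u$ satisfies $\partial_{\bar w}\gamma+a_w\gamma=0$.

At fixed $w$, the $\eta$-derivatives of $\Theta_\pm$ are bounded. So for nearby values of $\eta$ the norms on the coefficients $(u_\ha)$ are equivalent, and $K$ does not depend on $\eta$. By the implicit function theorem, $u$ is a smooth $\pA$-valued function of $\eta$. By elliptic regularity in $w$, it is smooth in all variables.

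\emph{The transverse equation.} Pulled back by $\varphi\gamma$, the operator $\db_A$ becomes
$$\db+b\,d\bar\eta,\qquad b=e^{-\ad u}a_\eta+\frac{1-e^{-\ad u}}{\ad u}\,\partial_{\bar\eta}u\ \in\pA .$$
Since $F_A^{0,2}=0$, the section $b$ is holomorphic in $w$, and (H) applies. Call the three solutions $\gamma_\infty,\gamma_\pm$.

On $\pR_\infty$ we get $b=0$. So $\Psi_\infty=\varphi\gamma_\infty$ is holomorphic, and $\varphi^{-1}\Psi_\infty=1+O(|\eta|^{-\delta})$.

On $\pR_\pm$, the section $b$ extends across $z_\pm=0$, smoothly in both variables by Cauchy's formula, with values there in $\fb_\pm$. Extend the bundle over $z_\pm=0$ by declaring $\varphi\gamma_\pm(e_\pm)$ to be a smooth frame. The integrable operator $\db+b\,d\bar\eta$ makes this extension holomorphic, and the frame defines a holomorphic reduction to $B_\pm$ along $z_\pm=0$.

\emph{Glueing.} Changing between the coordinates and frames of the three regions does not alter the components $u^\ha$. On $\pR_\pm\cap\pR_\infty$, the Campbell-Hausdorff formula gives $\gamma_\pm^{-1}\gamma_\infty=e^v$, with $v$ a small element of the algebra $\pA$ of the half-cylinder. Since $e^v$ is holomorphic in $w$, so is $v$. By (H), it extends smoothly to $z_\pm=0$, with values in $\fb_\pm$.

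Hence $f_\infty=\Psi_\infty(e_+)$ is an adapted holomorphic frame of both extensions over $R<|\eta|<2R$. Declare it to be an adapted frame over all of $\{|\eta|>R\}\subset\oX$, including $L$. This defines $E$, its two reductions, and its frame on $L$.

Along $C_+$ the inner frame differs from $f_\infty$ by $e^v$, and along $C_-$ it differs from $f_\infty q^\kappa$ by $e^v$. The function $e^{\chi(v)}$ has no winding, so the degrees are $0$ and $-\chi(\kappa)$. We have already seen (M1), and (M2) holds because $\gamma_\infty$ and $\gamma_\pm$ are close to $1$.
\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{unique}
Two framed instantons matched with the same framed parabolic bundle are isomorphic. Two framed parabolic bundles matched with the same framed instanton are isomorphic.
\end{proposition}

\begin{proof}
In the first case we have two metrics $h_1,h_2$ on $E|_X$ with $\Lambda F_{h_i}=0$. The function
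$$\tr(h_1^{-1}h_2)+\tr(h_2^{-1}h_1)-2N$$
is non-negative and subharmonic \cite{Do}. By (M1) and (M2) it is bounded, and it tends to zero uniformly as $|\eta|\to\infty$. Its average over the circle is a bounded subharmonic function on $\bR^3$, the points $\nu_j$ being removable. The means of this function over large spheres tend to zero by dominated convergence. So it vanishes, and $h_1=h_2$.

Now $\gamma=\varphi_1^{-1}\varphi_2$ is unitary, and $\nabla_0\gamma=O(r^{-1-\delta})$. By (M1), $\gamma\to1$ along $t=0$. Any distant point is joined to $t=0$ by a path of length $O(r)$ at constant radius, so $\gamma\to1$ in all directions.

In the second case, distinguish the frames of the second bundle by a prime. Condition (M1) gives $\Psi_\infty^{-1}\Psi_\infty'\to1$ as $|\eta|\to\infty$. The automorphism
$$\gamma=\Psi_\pm^{-1}\Psi_\pm'=e^{-v_\pm}\,\Psi_\infty^{-1}\Psi'_\infty\,e^{v'_\pm}$$
is holomorphic for all $\eta$ and small $z_\pm\neq0$; the second expression holds for large $|\eta|$. By \eqref{vest}, the quantity
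$$m(\rho)=\limsup_{z_\pm\to0}\ \sup_{|\eta|=\rho}|\gamma-1|$$
tends to zero as $\rho\to\infty$.

By \eqref{dw}, the oscillation of $\Theta_\pm$ over a disc $|\eta|\le\rho$ at fixed $z_\pm$ tends to zero with $z_\pm$. Apply the maximum principle in $\eta$ to each matrix entry of $\gamma-1$, in a weight basis of $\bC^N$. It bounds the same $\limsup$, taken over the whole disc, by $C_Nm(\rho)$. Letting $\rho\to\infty$, we see that $\gamma\to1$ as $z_\pm\to0$, locally uniformly in $\eta$.

Every component of the holomorphic section $\log\gamma$ therefore tends to zero in length. As in (H), $\log\gamma$ extends over $z_\pm=0$ with values in $\fb_\pm$. So the identification over $X$ extends to $\oX\setminus L$ and respects the reductions.

For large $|\eta|$, the function $f_\infty^{-1}f'_\infty$ is now holomorphic on each compact fibre. It is thus constant on the fibre, and lies in $B_+\cap B_-=T^c$. It tends to $1$ as $\eta\to\infty$, so the isomorphism extends over $L$ and respects the frames.
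\end{proof}

\subsection{The action}

It remains to prove \eqref{action}, and we may use the instanton of Proposition~\ref{up}. Extend $E_0$ over $C_+\cup C_-\cup L$, using $e_\pm$ along $C_\pm$ and $e_+$ along $L$. In the definition of $\Psi$, scale $y$ to zero and deform $\chi_\pm$ linearly to compactly supported cutoff functions of $|\eta|$. This gives a homotopy, at large radius, from $\varphi$ to an isomorphism $E_0\to E$ which extends smoothly over the three curves. So $E$ is topologically the result of glueing $P$ to the extended model by $\varphi$.

The extended model has a $T^c$-connection $A_1$ which is trivial in the frame $e_+$, and which in the frame $e_-$ is pulled back from the $\eta$-plane. It has the shape $-i(\tau\varpi+\beta)$ with $\tau=0$, and its Chern-Weil form vanishes. Compute $c(E)$ with a connection which equals $A$ for $r\le R$, is cut off to $A_0$ on $R\le r\le2R$, and passes from $A_0$ to $A_1$ on $2R\le r\le3R$.

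The first region contributes $\|F_A\|^2+o(1)$ to $8\pi^2c(E)$. The second contributes $O(1/R)$, since the curvature there is $O(R^{-2})$. On the third the connection has the shape $-i(\tau\varpi+\beta)$, so
$$\langle F\wedge F\rangle=d\big(\langle\tau,\tau\rangle\,d\varpi+2\langle\tau,d\beta\rangle\big)\wedge\varpi .$$
Over a large sphere $\int d\varpi=-2\pi k$ and $\int d\beta=2\pi\kappa$. Also $\tau=\mu+O(1/R)$ on the inner boundary and $\tau=0$ on the outer one. The third region thus contributes $-4\pi^2(k|\mu|^2-2\langle\mu,\kappa\rangle)+o(1)$. This proves \eqref{action}, and with it Theorem~\ref{main}. \qed

\section{Instantons of Finite Action}

We now show that the boundary condition \eqref{framing} is automatic.

\begin{theorem}\label{asymp}
Let $G$ be compact and connected, and let $k\ge0$. Every $G$-instanton on $X$ has a framing of some normalized type $(\mu,\kappa)$. The framing can be chosen so that
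$$|\nabla_0^j(\varphi^*A-A_0)|=O(r^{-2-j})\qquad\text{for all }j\ge0 .$$
\end{theorem}

By Theorem~\ref{main} it suffices to find a framing with some $\delta>0$. We use one result of Cherkis and Stern \cite[Section 1]{CS}: \emph{an anti-self-dual connection with $L^2$ curvature on a Hermitian vector bundle over $X$, for any $k\ge0$, satisfies $|F_A|=O(r^{-2})$.} Elliptic regularity in Uhlenbeck gauges \cite{DK}, in the charts of Lemma~\ref{charts}, then gives
\begin{equation}\label{quad}
|\nabla_A^jF_A|=O(r^{-2-j}).
\end{equation}

\subsection{The equations on a cylinder}

Put $s=\log r$. Horizontal lifts of rays identify the end with $[s_0,\infty)\times Y$, where $Y$ is a circle bundle over the unit sphere. It is a lens space if $k>0$, and $S^2\times S^1$ if $k=0$. Let $\Omega$ and $\star$ be the area form and Hodge star of the unit sphere. On $Y$ we have
$$\varpi=\varpi_\infty+O(e^{-s}),\qquad d\varpi_\infty=-\tfrac k2\Omega .$$
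Give $Y$ the metric $g_{S^2}+\varpi_\infty^2$ and the volume form $\Omega\wedge\varpi_\infty$. Errors written in terms of $s$ refer to this metric, and errors written in terms of $r$ refer to $g$.

Anti-self-duality says that $F_A=\varpi\wedge\iota_\theta F_A+V*\iota_\theta F_A$, where $\iota_\theta$ is contraction with $\partial_\theta$. Write
$$\iota_\theta F_A=r^{-2}f\,dr+r^{-1}\omega,$$
where $\omega$ is a one-form on $Y$ with $\iota_\theta\omega=0$. By \eqref{quad}, $f$ and $\omega$ are bounded on the cylinder with all covariant derivatives. In radial gauge, $A$ is a path $A_s$ of connections on $Y$, and
\begin{equation}\label{flow}
\partial_sA_s=-V\star\omega-e^{-s}f\varpi,\qquad F_{A_s}=Vf\Omega+e^{-s}\varpi\wedge\omega .
\end{equation}

Let $H$ be the holonomy around the circle fibres, a section of $\Ad P$. We extract from it a substitute for the Higgs field of a monopole, in the spirit of the truncated Higgs fields of \cite{CS}.

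\begin{lemma}\label{higgs}
There is a conjugacy class $\pC\subset G$ with $\mathrm{dist}(H,\pC)=O(1/r)$. There is a bounded section $\Phi$ of $\ad P$ over the end with
\begin{equation}\label{Phi}
\partial_s\Phi=\Phi+f+O(e^{-s}),\qquad d_{A_s}\Phi=\omega+O(e^{-s}).
\end{equation}
\end{lemma}

\begin{proof}
The form $H^{-1}\nabla_AH$ is the integral around the fibre of the parallel translates of $\iota_\theta F_A$. By \eqref{quad}, these translates vary by $O(r^{-3})$. Hence
$$H^{-1}\nabla_AH=2\pi\iota_\theta F_A+O(r^{-3}),\qquad (\Ad H-1)\iota_\theta F_A=O(r^{-3}).$$
In particular $\nabla_AH=O(r^{-2})$. Integrating along rays and along spheres gives $\pC$.

The normal space to $\pC$ at $h$ is $h\cdot\ker(\Ad h-1)$. So $H=he^{2\pi\zeta}$ uniquely, with $h\in\pC$ and $\zeta\in\ker(\Ad h-1)$ small. The map $H\mapsto2\pi\zeta$ is smooth and equivariant, and its derivative along $\pC$ is the orthogonal projection to this kernel. Since $\zeta=O(1/r)$, the second estimate above shows that $\iota_\theta F_A$ differs from its projection by $O(r^{-3})$. The first then gives
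$$\nabla_A\zeta=\iota_\theta F_A+O(r^{-3}).$$
Take $\Phi=r\zeta$.
\end{proof}

\subsection{A gradient inequality}

For a connection $A'$ and a section $\Phi$ on $Y$, consider the first order form of the two-dimensional Yang-Mills action,
$$\pL(A',\Phi)=\int_Y\Big(\tfrac12|\Phi|^2\,\Omega+\ell^{-1}\langle\Phi,F_{A'}\rangle\Big)\wedge\varpi_\infty .$$
Write $\pL(s)$ for its value on our solution, and set
$$\varepsilon(s)^2=\|\Phi+f\|_{L^2(Y)}^2+\|\omega\|_{L^2(Y)}^2 .$$
For any one-form $b$, Stokes' theorem gives
\begin{equation}\label{stokes}
\int_Y\langle\Phi,d_{A'}b\rangle\wedge\varpi_\infty=-\int_Y\langle d_{A'}\Phi\wedge b\rangle\wedge\varpi_\infty-\frac k2\int_Y\langle\Phi,\iota_\theta b\rangle\,\Omega\wedge\varpi_\infty .
\end{equation}
Taking $b=\partial_sA_s$, and using \eqref{flow} and \eqref{Phi}, we find
$$\pL'(s)=\varepsilon(s)^2+O(e^{-s}).$$
Since $\pL$ is bounded, it has a limit $\pL_\infty$, and
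\begin{equation}\label{tail}
D(s):=\int_s^\infty\varepsilon^2=\pL_\infty-\pL(s)+O(e^{-s}).
\end{equation}
As $\varepsilon^2$ is Lipschitz and integrable, $\varepsilon(s)\to0$.

\begin{proposition}\label{loj}
For large $s$, we have $|\pL(s)-\pL_\infty|\le C(\varepsilon(s)^2+e^{-s})$.
\end{proposition}

\begin{proof}
It suffices to prove such a bound along some subsequence of any sequence $s\to\infty$. The curvatures of the $A_s$ are bounded with all derivatives, and $\Phi$ is uniformly Lipschitz. So along a subsequence, after gauge transformations, $A_s\to A_\infty$ smoothly and $\Phi\to\Phi_\infty$ uniformly. Since $\varepsilon\to0$,
\begin{equation}\label{limit}
F_{A_\infty}=-\ell\Phi_\infty\Omega,\qquad d_{A_\infty}\Phi_\infty=0,\qquad \pL(A_\infty,\Phi_\infty)=\pL_\infty .
\end{equation}
Write $d=d_{A_\infty}$, $A_s=A_\infty+b$ and $\Phi=\Phi_\infty+\phi$. By the slice theorem we may suppose that $d^*b=0$, with $b$ and $\phi$ still tending to zero uniformly.

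We first use the holonomy. The fibre holonomy $H_\infty$ of $A_\infty$ lies in $\pC$. We have
$$H=H_\infty\exp\Big(-\oint b+O\big((\textstyle\oint|b|)^2\big)\Big),$$
where the integral uses parallel transport around the fibre. A parallel section $\zeta$ is fixed by $\Ad H_\infty$, and so is normal to $\pC$. By Lemma~\ref{higgs},
$$\Big|\oint\langle\zeta,b\rangle\Big|\le C|\zeta|\Big(e^{-s}+\big(\textstyle\oint|b|\big)^2\Big).$$
Let $\Pi$ be the $L^2$ projection to parallel sections. Integrating over the sphere, we get
\begin{equation}\label{pin}
\|\Pi\iota_\theta b\|\le C\big(e^{-s}+\|b\|_{L^2}^2\big).
\end{equation}

Next we show that the operator
$$\mathcal D(b,\phi)=\big(d^*b,\ db+\ell\phi\Omega,\ d\phi+[b,\Phi_\infty],\ \Pi\iota_\theta b\big)$$
is injective. On its kernel, applying $d^*$ to the third entry gives $d^*d\phi=0$. So $\phi$ is parallel, and $b$ takes values in the flat bundle $\ker\ad\Phi_\infty$.
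\begin{itemize}
\item If $k>0$, the form $b-(2\ell/k)\phi\varpi_\infty$ is harmonic. It vanishes, because $\pi_1(Y)$ is finite.
\item If $k=0$, pair the second entry with $\phi$ and integrate over a sphere. This gives $\phi=0$, so $b$ is a harmonic form with flat coefficients on $S^2\times S^1$.
\end{itemize}
In both cases $b=\zeta\varpi_\infty$ with $\zeta$ parallel. The last entry forces $b=0$, and then $\phi=0$.

The symbol of $\mathcal D$ is also injective, so $\|(b,\phi)\|_{H^1}\le C\|\mathcal D(b,\phi)\|_{L^2}$. For our solution, the expressions
\begin{align*}
F_{A_s}+\ell\Phi\Omega&=db+\ell\phi\Omega+\tfrac12[b\wedge b],\\
d_{A_s}\Phi&=d\phi+[b,\Phi_\infty]+[b,\phi]
\end{align*}
have $L^2$ norm $O(\varepsilon+e^{-s})$, by \eqref{flow} and \eqref{Phi}. Since $b\to0$ uniformly, the quadratic terms here and in \eqref{pin} can be absorbed. Thus
$$\|(b,\phi)\|_{H^1}\le C(\varepsilon+e^{-s}).$$

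Finally, expand $\pL$ about the limit. By \eqref{stokes} and \eqref{limit},
$$\pL(s)-\pL_\infty=-\frac k{2\ell}\int_Y\langle\Phi_\infty,\iota_\theta b\rangle\,\Omega\wedge\varpi_\infty+O\big(\|(b,\phi)\|_{H^1}^2\big).$$
As $\Phi_\infty$ is parallel, the linear term is controlled by \eqref{pin}.
\end{proof}

\subsection{The limit}

By \eqref{tail} and Proposition~\ref{loj}, we have $D\le C(-D'+e^{-s})$. Hence $D=O(e^{-4\delta s})$ for some $\delta\in(0,\frac14)$. All derivatives of $\omega$ are bounded, so interpolation on $[s,s+1]\times Y$ shows that they are all $O(e^{-\delta s})$.

By \eqref{flow}, the path $A_s$ now converges in the radial gauge to a connection $A_\infty$, and $f$ converges to a section $f_\infty$. In both cases the error is $O(e^{-\delta s})$ with all derivatives. By \eqref{limit}, $F_{A_\infty}=\ell f_\infty\Omega$ and $f_\infty$ is parallel. The fibre component of the first equation in \eqref{flow} integrates to
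$$\iota_\theta(A_s-A_\infty)=e^{-s}f_\infty+O(e^{-(1+\delta)s}).$$
A unit covector on the sphere has $g$-length $O(1/r)$. Therefore, with all derivatives,
\begin{equation}\label{expansion}
A=A_\infty+r^{-1}f_\infty\varpi_\infty+O(r^{-1-\delta}).
\end{equation}

The holonomy group of $A_\infty$ commutes with $f_\infty$. Its restricted holonomy group is generated by $f_\infty$, and $\pi_1(Y)$ is cyclic. So it lies in the group generated by a torus and one element centralizing that torus. Since $G$ is connected, such a group lies in a maximal torus. We may therefore reduce $A_\infty$ to $T$.

As $\iota_\theta F_{A_\infty}=0$, the fibre holonomy is a constant $e^{2\pi i\mu}$. Then $A_\infty+i\mu\varpi_\infty$ descends to a $T$-connection on $S^2$. Its curvature is $-\frac i2\kappa\Omega$ for some $\kappa\in\Gamma$, and this determines it up to isomorphism. Changing the reduction and the logarithm $\mu$ realizes the action of the affine Weyl group on $(\mu,\kappa)$. So we may take the type to be normalized.

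By \eqref{model}, the Abelian solution of this type has an expansion \eqref{expansion} with the same $A_\infty$ and $f_\infty$. Comparing the two radial gauges gives a framing. This proves Theorem~\ref{asymp}. \qed

\section{Monads and Bows}

The holomorphic data in Theorem~\ref{main} do not involve $\mu$. Any description of them found in the study of generic holonomy therefore applies on the walls of the alcove as well.

Take $k=1$, $G=SU(2)$, $\mu=\lambda\diag(1,-1)$ and $\kappa=-m\diag(1,-1)$. The normalized types are
\begin{equation}\label{su2}
0<\lambda<\tfrac12,\ m\in\bZ;\qquad \lambda=0,\ m\le0;\qquad \lambda=\tfrac12,\ m\ge0 .
\end{equation}
The surface used in \cite{CH1} is the blow-up of $\oX$ at $C_+\cap L$. A bundle on it which is trivial on the exceptional curve is pulled back from $\oX$. Moreover, our frame on $L$ extends uniquely to an adapted frame along $C_+$. So framed parabolic bundles are exactly the Holomorphic Data I of \cite[Section 4]{CH1}. These are rank two bundles with $c_1=0$, with subbundles $\mathcal O$ on $C_+$ and $\mathcal O(-m)$ on $C_-$, and with a compatible trivialization on $C_+$ and over $\eta=\infty$. It is shown there that they are equivalent to systems of sheaves on $\bP^1$, to tuples of matrices, to monads, and to bow complexes of ranks $c_2$ and $c_2+m$.

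\begin{corollary}
For each $(\lambda,m)$ in \eqref{su2}, the framed $SU(2)$ instantons on the Taub-NUT space of this type and of action $8\pi^2(c_2+2\lambda m+\lambda^2)$ are classified by the monads, or equivalently the bow complexes, of \cite{CH1} with invariants $c_2$ and $m$. Every $SU(2)$ instanton occurs, including those with asymptotic holonomy $\pm1$.
\end{corollary}

\section{Conclusion}

Theorems \ref{main} and \ref{asymp} reduce the classification of all instantons on multi-Taub-NUT spaces to algebraic geometry. The point that makes non-generic holonomy accessible is that the flags are governed by the holonomy at large finite radius, namely the segment in \eqref{normal}, and not only by its limit. For fixed $\kappa$, the moduli spaces for all $\mu$ satisfying \eqref{normal} are canonically in bijection.

\emph{Calorons:} For $k=0$ the surface is $\bP^1\times\bP^1$. When $G$ is simple and simply connected, framed parabolic bundles on it are the based maps from $\bP^1$ to the Kashiwara flag scheme of the affine Kac-Moody group \cite{BFG}. So all calorons are described by rational maps of the kind proposed by Garland and Murray \cite{GM}, for the exceptional groups as for the classical ones.

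\emph{What remains:} Our correspondence is a bijection, and we have not studied the hyperk\"ahler metrics on the moduli spaces. For non-generic holonomy we obtain bow complexes, but we have not constructed the Nahm transform itself. The $D_k$ ALF spaces, where the two ends of each cylinder are exchanged at infinity, are not treated here.

\end{document}
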